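\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\sH}{\mathsf H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Nonlocalized heterogeneity in oscillatory reaction diffusion media: Phase locking and the Whitham equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a spectrally stable oscillation of a reaction diffusion system with nonzero nonlinear dispersion stays phase locked for all time under any small spatial heterogeneity of the kinetics. This holds in every dimension, with a threshold independent of the size of the medium. The heterogeneity need not be localized, periodic or slowly varying. The phase follows a Whitham averaged equation, which gives the common frequency in terms of the spectral edge of a Schr\"odinger operator. On a torus of any size, all nearby solutions converge to a single time-periodic state. The main new tool is an approximate maximum principle for the local period, valid for systems.
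\end{abstract}
\maketitle

\section{Introduction}

In this paper we ask whether an infinitely extended oscillatory medium can remain synchronized when its natural frequency varies from place to place. We show that, for reaction diffusion systems satisfying a generic condition on nonlinear dispersion, it always does if the variations have small amplitude. We also identify the common frequency to leading order.

The question goes back to the 1980s. For lattices of phase oscillators with odd coupling and independent random frequencies, Strogatz and Mirollo \cite{SM} showed that the probability of phase locking tends to zero as the lattice grows. Sakaguchi, Shinomoto and Kuramoto \cite{SSK} argued that coupling which is not odd reverses this conclusion. Their continuum phase equation transforms into a Schr\"odinger equation, whose ground state entrains the whole medium. See \cite{KE} for chains, and \cite{BT} for the resulting wave patterns.

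These arguments rest on phase models. The reaction diffusion systems from which such models are derived have no comparison principle, and the usual justification of the phase description covers only a finite time. On a bounded domain, persistence of hyperbolic periodic orbits gives locking below a threshold that degenerates as the domain grows. On the whole space, the rigorous results known to us concern one localized inhomogeneity, either radially symmetric \cite{KS} or in a model equation \cite{JV}, or else homogeneous media \cite{GS,DSSS,JNRZ,AdR}.

Here we prove the prediction of \cite{SSK} for the full system and for arbitrary small heterogeneity. We start from the idea of Johnson, Noble, Rodrigues and Zumbrun \cite{JNRZ}: extract the phase by a nonlinear change of variables, show that the remainder is one order smaller, and recognize what is left as a forced Whitham equation. In \cite{JNRZ} the estimates close by decay in time. In a heterogeneous medium nothing decays, and we close them by a maximum principle for the local period.

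\medskip
Consider
\begin{equation}\label{rd}
u_t=D\Delta u+f(u)+g(x,u),\qquad x\in\R^d,\quad u\in\R^n,
\end{equation}
under the following assumption.
\begin{enumerate}
\item[(H1)] $f$ is smooth, $D+D^T$ is positive definite, and $\dot u=f(u)$ has a nonconstant solution $\bar u$ of minimal period one.
\end{enumerate}
We write $\|g\|$ for the $C^3$ norm of $g$ on the product of $\R^d$ with a fixed bounded neighborhood of the orbit of $\bar u$.

Let $\mathcal M(s)$ be the monodromy matrix of $\dot v=(df(\bar u(t))-sD)v$, where $s=|\xi|^2$ and $\xi$ is the Fourier variable. As in \cite{GS}, we impose the \emph{diffusive spectral stability} conditions:
\begin{enumerate}
\item[(D1)] For $s>0$, the spectrum of $\mathcal M(s)$ lies in the open unit disk.
\item[(D2)] $\mathcal M(0)$ has $1$ as an algebraically simple eigenvalue, and its other eigenvalues lie in the open unit disk.
\item[(D3)] $a:=\int_0^1\bar u^{ad}\cdot D\bar u'\,dt>0$.
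\end{enumerate}
Here $\bar u^{ad}$ is the periodic solution of $\dot v=-df(\bar u)^Tv$ with $\bar u^{ad}\cdot\bar u'=1$. Our last assumption is that nonlinear dispersion does not vanish:
\begin{enumerate}
\item[(H2)] $b:=\int_0^1\bar u^{ad}\cdot D\bar u''\,dt\neq0$.
\end{enumerate}
We write $A\lesssim B$ for $A\le CB$ with $C$ depending only on $d$, $D$, $f$ and $\bar u$.

Substituting $u\approx\bar u(t+h(x,t))$ in \eqref{rd} and averaging over a period gives the formal Whitham equation
\begin{equation}\label{hj}
h_t=a\Delta h+b|\nabla h|^2+V(x),\qquad V(x):=\int_0^1\bar u^{ad}\cdot g(x,\bar u)\,dt.
\end{equation}
The Cole--Hopf variable $e^{bh/a}$ solves a linear equation with generator $a\Delta+\frac baV$. We therefore set
$$
\Lambda:=\frac ab\,\sup\operatorname{spec}_{L^2(\R^d)}\Big(a\Delta+\frac baV\Big).
$$

\begin{lemma}\label{scalar}
If $h(\cdot,0)$ is bounded, the Cole--Hopf solution of \eqref{hj} satisfies $h(x,t)/t\to\Lambda$ for every $x$.
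\end{lemma}

This standard fact is proved in Appendix \ref{app}. Our main results are the following two theorems.

\begin{theorem}\label{main}
Assume (H1)--(H2) and (D1)--(D3). There is $\eps_0>0$, depending only on $d$, $D$, $f$ and $\bar u$, with the following property. Let $u_0=\bar u(\Psi_0)+v_0$, with $\Psi_0\in C^2(\R^d)$ and $v_0$ uniformly continuous, and suppose that
$$
E_0:=\|g\|+\|v_0\|_{L^\infty}+\|\nabla\Psi_0\|_{L^\infty}^2+\|\nabla^2\Psi_0\|_{L^\infty}\le\eps_0 .
$$
Then the solution of \eqref{rd} with datum $u_0$ is global, and there is a real phase $\Psi(x,t)$ such that, for all $t\ge1$,
\begin{align}
\|u(t)-\bar u(\Psi(t))\|_{L^\infty}+\|\nabla\Psi(t)\|_{L^\infty}&\lesssim E_0^{1/2},\label{est1}\\
\|u(t+1)-u(t)\|_{L^\infty}&\lesssim E_0,\label{est2}\\
\|\Psi(t)-t-h(t)\|_{L^\infty}&\lesssim E_0^{1/10}(1+E_0t),\label{est3}
\end{align}
where $h$ solves \eqref{hj} with $h(0)=\Psi_0$. In particular, the phase difference between any two points stays bounded for all time. If $\Psi_0$ is bounded, then for every $x$
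\begin{equation}\label{freq}
\limsup_{t\to\infty}\Big|\frac{\Psi(x,t)}t-1-\Lambda\Big|\lesssim E_0^{11/10}.
\end{equation}
\end{theorem}

\begin{theorem}\label{periodic}
Assume (H1)--(H2) and (D1)--(D3). After decreasing $\eps_0$, the following hold.

(i) Let $g$ be periodic in $x$ with respect to any full-rank lattice, with $\|g\|\le\eps_0$. Then \eqref{rd} has a lattice-periodic solution $u_*$ that is periodic in time, with period $p_*$ satisfying
$$
|p_*^{-1}-1-\Lambda|\lesssim\|g\|^{11/10}.
$$
It satisfies \eqref{est1} with $E_0=\|g\|$. Every solution as in Theorem \ref{main} with lattice-periodic $\Psi_0$ and $v_0$ converges uniformly and exponentially to a time translate of $u_*$.

(ii) For every sufficiently small $g$, periodic or not, \eqref{rd} has a time-periodic solution on $\R^d$ that satisfies \eqref{est1} with $E_0=\|g\|$ and has period $1+O(\|g\|)$.
\end{theorem}

\begin{remark}
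If $D$ is a multiple of the identity, (D1)--(D3) hold for every exponentially stable limit cycle. For the complex Ginzburg--Landau equation
$$
A_t=(1+ic_1)\Delta A+A-(1+ic_2)|A|^2A,\qquad c_2\ne0,
$$
after rescaling time, they reduce to $1+c_1c_2>0$, and (H2) reduces to $c_1\ne c_2$.
\end{remark}

\begin{remark}
Take $g=\eps v(x)f(u)$, so that the natural frequency at $x$ is $1+\eps v(x)$ and $V=\eps v$. Let $v$ interpolate, through a smooth nonnegative lattice partition of unity, independent random variables uniformly distributed on $[-1,1]$. Then $\Lambda=\eps\operatorname{sgn}b$ almost surely, because $v$ is close to each of $\pm1$ on arbitrarily large balls. To leading order, the infinite medium is entrained by its fastest regions if $b>0$, and by its slowest if $b<0$.
\end{remark}

\begin{remark}
The exponent in \eqref{est1} is optimal, and \eqref{est1} fails if $b=0$; see Remark \ref{sharp}. We do not claim that the exponents in \eqref{est3} and \eqref{freq} are optimal.
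\end{remark}

\subsection{Discussion and open problems}

For equation \eqref{hj} itself, a uniform gradient bound is classical. The frequency $h_t$ obeys the maximum principle, and the coercive term $b|\nabla h|^2$ converts a bound on $h_t$ into one on $\nabla h$. The second step tolerates small errors. The first does not: errors committed at each oscillation could accumulate. Indeed, for inviscid Hamilton--Jacobi equations, bounded time-dependent forcing can produce unbounded gradients \cite{KKS}.

We therefore compare the solution of \eqref{rd} directly with its own time translate. Over many periods, their difference evolves by a heat kernel plus a small kernel of no sign. Near a point where the two solutions touch, they nearly coincide, so the coefficients are nearly periodic in time. The evolution is then nearly a power of a single operator $K$.

Although $K$ is not positive, a suitable rational function of $K$ is. Large powers of $K$ can be recovered from it with coefficients that are positive up to an exponentially small error. Consequently the maximum principle fails at time $t$ only by a relative amount $O(e^{-ct})$, which is summable. This is the content of Proposition \ref{positivity}.

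Three ingredients of that proposition are borrowed: invariant cones in the manner of Birkhoff, a Harnack inequality with a power as in \cite{Wa}, and the saddle point proof of positivity of coefficients of large powers \cite{DA}. Their combination appears to be new.

Some questions remain. For nonperiodic $g$, we do not prove that $\Psi/t$ has a limit, only that its limit points do not depend on $x$ and, for bounded $\Psi_0$, satisfy \eqref{freq}. We also do not treat unbounded disorder, where rare regions should desynchronize locally.

\section{Preliminaries}

Cutting off $f$ and $g$ away from the orbit of $\bar u$, we may assume that they are bounded with bounded derivatives. Solutions are then global, and those we construct never see the cutoff.

The hyperplanes $\bar u^{ad}(\theta)^\perp$ form an orientable, hence trivial, bundle over the circle. Choose a smooth $1$-periodic $n\times(n-1)$ matrix $Q_\perp$ whose columns span them, and put $Q=(\bar u',Q_\perp)$. The first row of $Q^{-1}$ is $\bar u^{ad}$. As long as $u$ takes values in a small tube about the orbit, we may write
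$$
u=\bar u(\Psi)+Q_\perp(\Psi)z,\qquad \psi:=\Psi-t,\qquad Y:=(\psi,z),
$$
with $\Psi$ real and continuous. Let $\Pi$ be the projection onto the first coordinate, and set
$$
\cB=Q^{-1}DQ,\qquad \cA=Q^{-1}\big(df(\bar u)Q-Q'\big).
$$
The equations for $\bar u'$ and $\bar u^{ad}$ give $\cA\Pi=\Pi\cA=0$. By the chain rule,
\begin{equation}\label{Yeq}
Y_t=\cB(\Psi)\Delta Y+\cA(\Psi)Y+\cN,
\end{equation}
where, with $Q$ and $\bar u$ evaluated at $\Psi$,
\begin{equation}\label{N}
\cN=Q^{-1}\big(D\bar u''|\nabla\psi|^2+g(x,\bar u)\big)
+O\Big(|z|\big(|z|+|\Delta Y|+|\nabla Y|^2+\|g\|\big)+|\nabla z||\nabla Y|\Big).
\end{equation}
Define
$$
\rho_0(t)=\|z(t)\|_{L^\infty}+\|\nabla Y(t)\|_{L^\infty},\qquad
\rho(t)=\|z(t)\|_{L^\infty}+\|\nabla Y(t)\|_{C^2}.
$$
If $\rho\le m$ and $\|g\|\le m^2$ with $m$ small, then
\begin{equation}\label{crude}
|Y_t|\lesssim m,\qquad |\cN|+|\nabla\cN|\lesssim m^2 .
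\end{equation}

For bounded $\cF(x,t)$, iteration of Duhamel's formula shows that the fundamental solution of $v_t=D\Delta v+\cF v$ satisfies, on bounded time intervals,
\begin{equation}\label{gauss}
|\Gamma(x,t;y,s)|\le C(t-s)^{-d/2}e^{-c|x-y|^2/(t-s)} .
\end{equation}

\begin{lemma}\label{short}
(i) For each $T_0$, $\|u(t)-\bar u(t+\Psi_0)\|_{L^\infty}\le C(T_0)E_0$ on $[0,T_0]$. If $E_0$ is small, then $\rho\lesssim E_0^{1/2}$ on $[1,4]$.

(ii) If $\rho_0(t)+\|g\|$ is small, then $u$ stays in the tube on $[t,t+4]$, and $\rho\lesssim\rho_0(t)+\|g\|$ on $[t+\frac12,t+4]$.
\end{lemma}

\begin{proof}
For (ii), note that $\nabla u$ solves the linearized equation with source $\nabla_xg$. Parabolic smoothing bounds $\|\nabla u\|_{C^2}$ on $[t+\frac12,t+4]$ as claimed, and gives $\|\Delta u(s)\|_{L^\infty}\lesssim(s-t)^{-1/2}(\rho_0(t)+\|g\|)$. At each $x$, therefore, $u$ solves $\dot u=f(u)$ up to a forcing of size $O(\rho_0(t)+\|g\|)$ in $L^1_t$. This bounds $z$.

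For (i), $\bar u(t+\Psi_0)$ solves \eqref{rd} up to an error $O(E_0)$ in $L^\infty$. Duhamel's formula gives the first claim, and also bounds the gradient of the difference at $t=\frac12$ by $CE_0$. Now apply (ii).
\end{proof}

We fix the integer ambiguity in $\Psi$ by requiring that $\Psi(0)$ be close to $\Psi_0$.

\section{Linear estimates}

Let $\gamma_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$. Let $G(\theta,t,x)$ be the convolution kernel of the solution operator, from time $0$ to time $t$, of
\begin{equation}\label{frozen}
Y_t=\cB(\theta+t)\Delta Y+\cA(\theta+t)Y.
\end{equation}
This is the linearization of the homogeneous system about $\bar u(\theta+t)$, written in the frame $Q$. As in \cite{JNRZ}, $G$ consists of a phase part and a remainder that decays faster.

\begin{proposition}\label{green}
Uniformly in $\theta$, for $t>0$ and $0\le j\le2$,
\begin{equation}\label{G1}
\int|\nabla^jG|\Big(1+\frac{|x|}{\sqrt t}\Big)dx\lesssim t^{-j/2},\qquad
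\int|(I-\Pi)G|\Big(1+\frac{|x|}{\sqrt t}\Big)dx\lesssim\frac1{1+t}.
\end{equation}
Moreover, uniformly in $\theta$,
\begin{equation}\label{G2}
\sup_xe^{3|x|}\big|(at)^{d/2}G(\theta,t,\sqrt{at}\,x)-\gamma_1(x)\Pi\big|\to0\quad\text{as }t\to\infty .
\end{equation}
\end{proposition}

\begin{proof}
For $t\le1$ these are standard parabolic bounds. For small complex $\xi$, (D2) and analytic perturbation theory give
$$
\hat G=e^{\lambda_c(\xi)t}\big(\Pi+O(|\xi|^2)\big)+O(e^{-ct}),\qquad \lambda_c(\xi)=-a\,\xi\cdot\xi+O(|\xi|^4).
$$
Use (D3) for small $|\Re\xi|$, (D1) and compactness for intermediate $|\Re\xi|$, and the positivity of $D+D^T$ for large $|\Re\xi|$. For small $|\Im\xi|$ we obtain
$$
|\hat G|\lesssim e^{t(C|\Im\xi|^2-c|\Re\xi|^2)},\qquad
|(I-\Pi)\hat G|\lesssim(|\xi|^2+e^{-ct})\,e^{t(C|\Im\xi|^2-c|\Re\xi|^2)} .
$$
Shifting the contour of the inverse Fourier transform to $\Im\xi=ct^{-1/2}x/|x|$ gives \eqref{G1}. Shifting it to $\Im\xi=3(at)^{-1/2}x/|x|$, rescaling, and using dominated convergence gives \eqref{G2}.
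\end{proof}

We now turn to the key estimate. We consider bounded continuous functions $w=(\alpha,\zeta):\R^d\to\R\times\R^{n-1}$, with $|w|:=|\alpha|+|\zeta|$. Let $\sH$ be convolution with $\gamma_1$, and let
$$
J(x)=e^{-2|x|},\qquad \tilde J(x)=e^{-3|x|}.
$$

\begin{proposition}\label{positivity}
There are $\eps,c,C>0$, depending only on $d$, with the following property. Let $K_j$, $-\ell\le j\le-1$, be linear operators, and let $w_j=(\alpha_j,\zeta_j)$ satisfy $w_{j+1}=K_jw_j$. Suppose that, pointwise and for every $w$,
\begin{align}
|K_jw-\sH\Pi w|&\le\eps\,\tilde J*|w|,\label{A1}\\
|K_{j+1}w-K_jw|&\le(J*|w_{j-1}|)\,(\tilde J*|w|)\qquad(-\ell<j<-1).\label{A2}
\end{align}
If $|w_j|\le1$ and $\alpha_j\ge0$ for $j\le-1$, and if $\alpha_0(x_0)\le0$, then
$$
|w_0(x_0)|+(J*|w_{-1}|)(x_0)\le Ce^{-c\ell}.
$$
\end{proposition}

\begin{proof}
We may take $x_0=0$ and $\ell$ large. Constants $C$ do not depend on $\eps$, $\ell$, or the parameters $N,\mu,L$ introduced below. We use freely that $J*\tilde J\le CJ$ and $C^{-1}J\le\gamma_1*J\le CJ$.

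\medskip
{\it (i) (Local averages).}
Put $A_j=J*\alpha_j$ and $Z_j=J*|\zeta_j|$. By \eqref{A1}, for $j\le-1$,
$$
|A_{j+1}-\sH A_j|+Z_{j+1}\le C\eps(A_j+Z_j),\qquad A_j\le C\,\sH A_j .
$$
For small $\eps$, induction gives $Z_j\le A_j+e^{-(j+\ell)}\int J$. Hence, for $-\ell/2\le j\le-1$, the function $\hat w_j:=w_j+(e^{-\ell/2},0)$ belongs to the cone
$$
\cC=\{(\alpha,\zeta):\ \alpha\ge0,\ J*|\zeta|\le J*\alpha\}.
$$
Let $B_j=J*(\alpha_j+e^{-\ell/2})$. Then $|B_{j+1}-\sH B_j|\le C\eps\,\sH B_j$. For indices in $[-\ell/2,-1]$ we thus have
\begin{equation}\label{B}
\begin{gathered}
J*|w_j|\le2B_j\le C,\qquad B_j(y)\ge e^{-2|y|}B_j(0),\qquad B_j\le CB_{j+1},\\
e^{-C\eps k}\,\sH^kB_j\le B_{j+k}\le e^{C\eps k}\,\sH^kB_j .
\end{gathered}
\end{equation}
It suffices to prove that $B_{-1}(0)\le Ce^{-c\ell}$.

\medskip
{\it (ii) (Positivity of a resolvent).}
Let $K$ be any operator satisfying \eqref{A1}. Let $w=(\alpha,\zeta)\in\cC$ and
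$$
U=(U_1,U_2)=\sum_{j\ge1}2^{-j}K^jw .
$$
We claim that
\begin{equation}\label{res}
U_1\ge\sum_{j\ge1}(2+C\eps)^{-j}\sH^j\alpha,\qquad |U_2|\le C\eps U_1,\qquad J*|w|\le CU_1 .
\end{equation}
By approximation we may assume that $\inf\alpha>0$. Suppose that, for some fixed $M$,
\begin{equation}\label{P}
J*(|w|+|U|)\le2MU_1 .
\end{equation}
Since $2U=K(w+U)$, \eqref{A1} gives
$$
|2U_1-\sH(\alpha+U_1)|+2|U_2|\le2M\eps U_1 .
$$
Iterating this inequality yields \eqref{res}. If $2M\eps\le1$, it also yields $U_1\ge3^{-j}\sH^j(\alpha+U_1)$ for every $j\ge1$.

Now $\sum_{j\ge1}6^{-j}\gamma_j\ge cJ$, as one sees by keeping the term with $j\approx|x|/3$. Therefore $J*(\alpha+U_1)\le M_0U_1$, with $M_0$ depending only on $d$. Taking $M=2M_0$, we find that \eqref{P} implies the same inequality with $M$ in place of $2M$.

Deform $\sH\Pi$ linearly to $K$. At the start, $U_2=0$, $U_1\ge0$ and $2U_1=\sH(\alpha+U_1)$, so \eqref{P} holds by the same computation. Along the deformation $U$ is continuous in $L^\infty$, and \eqref{P} forces $\inf U_1>0$. Thus \eqref{P} persists, and \eqref{res} follows.

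\medskip
{\it (iii) (A positive function of $K$).}
For small $\kappa>0$ and $\eta=\kappa^{5/4}$, set
\begin{equation}\label{phi}
\chi(\lambda)=\frac{1-\kappa\lambda+\eta/(2-\lambda)}{1-\kappa+\eta},\qquad \phi(\lambda)=\lambda\chi(\lambda).
\end{equation}
Thus $(1-\kappa+\eta)\phi(K)w=Kw-\kappa K^2w+\eta U$. Since $\gamma_2$ is a constant multiple of $\gamma_1^{1/4}\gamma_3^{3/4}$, Young's inequality gives $\kappa\gamma_2\le\gamma_1+C\kappa^{4/3}\gamma_3$. We fix $\kappa$ so small that
\begin{equation}\label{young}
\gamma_1-\kappa\gamma_2\ge-\tfrac14\,3^{-3}\eta\,\gamma_3
\end{equation}
and Lemma \ref{coeff} applies.

By \eqref{A1} and \eqref{res}, $Kw$ and $K^2w$ differ from $(\sH\alpha,0)$ and $(\sH^2\alpha,0)$ by at most $C\eps U_1$. So the second component of $(1-\kappa+\eta)\phi(K)w$ is bounded by $C\eps U_1$. Its first component is at least
$$
\sH\alpha-\kappa\sH^2\alpha+(\eta-C\eps)U_1\ \ge\ \tfrac12\eta U_1 .
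$$
Hence, for small $\eps$,
\begin{equation}\label{cone}
\phi(K)\,\cC\subset\cC,\qquad (\phi(K)w)_1\ge k_\eps*\alpha\quad\text{for }w\in\cC,
\end{equation}
where
$$
k_\eps=\frac{\gamma_1-\kappa\gamma_2+(\eta-C\eps)\sum_{j\ge1}(2+C\eps)^{-j}\gamma_j}{1-\kappa+\eta}\ \ge\ cJ .
$$
The kernel $k_\eps$ is even, with mass $1-O(\eps)$ and bounded second moment. The kernel of $\phi(\sH)$ is $k_0$, a probability density with exponential tails. It follows that, for small $\mu\ge0$, both $K$ and $\phi(K)$ have operator norm at most $1+C(\mu+\eps)$ with respect to
$$
\|w\|_\mu:=\sup_ye^{-2\mu|y|}|w(y)| .
$$

Write $\chi(\lambda)^{-N}=\sum_{s\ge0}c_{N,s}\lambda^s$. Then
\begin{equation}\label{identity}
K^N=\sum_{s\ge0}c_{N,s}\,\phi(K)^NK^s .
\end{equation}
Lemma \ref{coeff} provides an interval $I\subset(0,\frac12)$ and $c_0\in(0,1)$ such that, for large $N$ and small $\eps$,
\begin{equation}\label{cs}
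c_{N,s}>0\ \text{ if }s/N\in I,\qquad \sum_{s/N\notin I}|c_{N,s}|(1+C\eps)^s\le e^{-c_0N}.
\end{equation}
Since $\chi(1)=1$, the coefficients with $s/N\in I$ have sum between $\frac12$ and $2$.

Put $\nu=c_0/100$. We choose, in this order, $\mu$ small, an integer $L\ge10$ large, and $\eps$ small, so that $C\mu$, $C/(\mu^2L)$ and $C\eps L$ are at most $\nu/2$ for all constants $C$ that occur below.

\medskip
{\it (iv) (A Harnack inequality).}
Let $N\le N_2:=\lfloor\ell/(2L+2)\rfloor$, $k=LN$ and $\beta_N=B_{-N}(0)$. For $1\le j\le N$, put $k'=k+N-j$, so that $k\le k'\le1.1k$. By \eqref{B} and H\"older's inequality,
$$
\begin{aligned}
B_{-j}(y)&\le e^{C\eps k}\Big(\int\gamma_kB_{-N-k}^{4/3}\Big)^{3/4}\Big(\int\gamma_{k'}(y-\cdot)^4\gamma_k^{-3}\Big)^{1/4}\\
&\le Ce^{C\eps k+C|y|^2/k}\beta_N^{3/4}.
\end{aligned}
$$
We use this for $|y|\le N/\mu$, and the bound $B_{-j}\le C$ elsewhere. Since $B_{-N-1}\le CB_{-N}$, we obtain
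\begin{equation}\label{harnack}
B_{-j}(y)\le\delta e^{\mu|y|}\quad(1\le j\le N+1),\qquad \delta:=C\big(e^{2\nu N}\beta_N^{3/4}+e^{-N}\big).
\end{equation}

\medskip
{\it (v) (Conclusion).}
Let $K=K_{-N}$. By \eqref{A2} and \eqref{harnack}, $\|(K_i-K)w_i\|_\mu\le CN\delta^2$ for $-N\le i\le-1$. Therefore
$$
\|K^sw_{-N}-w_{s-N}\|_\mu\le CN^2e^{\nu N}\delta^2\qquad(0\le s\le N).
$$
Apply \eqref{identity} to $w_{-N}$ and use \eqref{cs}. This gives
$$
w_0(0)=\sum_{s/N\in I}c_{N,s}\big(\phi(K)^N\hat w_{s-N}\big)(0)
+O\Big(e^{\nu N}\big(e^{-c_0N}+e^{-\ell/2}\big)+N^2e^{2\nu N}\delta^2\Big).
$$
For $s/N\in I$, \eqref{cone} and \eqref{B} give
$$
\begin{aligned}
\big(\phi(K)^N\hat w_{s-N}\big)_1(0)&\ge c\,\big(k_\eps^{*(N-1)}*B_{s-N}\big)(0)\\
&\ge c\,e^{-C\eps N}\beta_N\int\big(k_\eps^{*(N-1)}*\gamma_s\big)(y)\,e^{-2|y|}dy\\
&\ge c\,e^{-C\eps N-C\sqrt N}\beta_N .
\end{aligned}
$$
The last step is Jensen's inequality: the kernel has mass at least $e^{-C\eps N}$ and, once normalized, second moment at most $CN$.

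Since $\alpha_0(0)\le0$, there is $N_1$, independent of $\eps$ and $\ell$, such that
\begin{equation}\label{dich}
\beta_N\le\tfrac12e^{-c_0N/2}+e^{8\nu N}\beta_N^{3/2}\qquad(N_1\le N\le N_2).
\end{equation}

We show by induction that $\beta_N\le e^{-c_0N/2}$ in this range. If this holds for $N-1$, then $\beta_N\le C\beta_{N-1}\le Ce^{-c_0N/2}$. After enlarging $N_1$, this gives $e^{8\nu N}\beta_N^{1/2}\le\frac12$, and \eqref{dich} completes the step.

To start the induction, note that \eqref{A1} and $\alpha_0(0)\le0$ give $(\sH^{N_1}\alpha_{-N_1})(0)\le CN_1\eps$. As $0\le\alpha_{-N_1}\le1$, this makes $\beta_{N_1}$ as small as we wish once $\eps$ is small and $\ell$ is large.

Finally, \eqref{harnack} with $N=N_2$ gives $B_{-1}(0)\le Ce^{-c\ell}$.
\end{proof}

\section{Nonlinear stability estimates}

Throughout this section $m$ is small and $\|g\|\le m^2$. We do not use (H2).

\subsection{Perturbation equations and the local period}

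Let $u$ be a solution with $\rho\le m$ on the time interval considered. For $p$ near $1$, set
$$
v^p(t)=u(t+p)-u(t),\qquad w^p=(\alpha^p,\zeta^p)=Q(\Psi)^{-1}v^p .
$$
Because \eqref{rd} is autonomous,
\begin{equation}\label{vp}
v^p_t=D\Delta v^p+\cF^pv^p,\qquad \cF^p=\int_0^1\partial_u(f+g)(x,u+sv^p)\,ds .
\end{equation}
By \eqref{crude}, $|w^1|\lesssim m$ and $\partial_pw^p=(1,0)+O(m+|p-1|)$. Thus $\frac12\le\partial_p\alpha^p\le2$ for $p$ near $1$. The function $p\mapsto\alpha^p(x,t)$ therefore has a unique zero $P(x,t)=1+O(m)$, which we call the \emph{local period}.

\begin{lemma}\label{reduction}
There is an integer $\tau\ge2$ such that the following holds if $m$ and $|p-1|$ are small. Put $t_j=t_0+j\tau p$ and use the space variable $x/\sqrt{a\tau}$. Let $K_j$ be the solution operator of \eqref{vp} from $t_j$ to $t_{j+1}$, written in the frame $Q(\Psi)$. Then $K_j$ satisfies \eqref{A1}, and
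\begin{equation}\label{nonaut}
|K_{j+1}w-K_jw|\lesssim\big(J*|w^p(t_{j-1})|\big)\,\big(\tilde J*|w|\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{G2}, we may fix $\tau$ so large that the solution operator of \eqref{frozen} over time $\tau$ satisfies \eqref{A1} with $\eps/2$, for every $\theta$.

Fix $x$ and take $\theta=\Psi(x,t_j)$. At a point $(y,t_j+s)$ with $0\le s\le\tau p$, the matrices $\cF^p$ and $Q(\Psi)$ differ from $df(\bar u(\theta+s))$ and $Q(\theta+s)$ by at most $C(m+|p-1|)(1+|x-y|)$. By Duhamel's formula and \eqref{gauss}, the kernel of $K_j$ at $(x,y)$ differs from that of \eqref{frozen} by at most $C(m+|p-1|)e^{-c|x-y|^2}$. This proves \eqref{A1}.

Next, $\cF^p(s)$ is a Lipschitz function of $u(s)$ and $u(s+p)$, and $Q(\Psi(s))$ is a Lipschitz function of $u(s)$. When $s\in[t_j,t_{j+1}]$ is replaced by $s+\tau p$, each of them changes by at most $C\sum_{i=0}^\tau|v^p(s+ip)|$. All times in this sum lie in $[t_j,t_{j+2}]$. By \eqref{gauss}, the change at a point $y$ is at most
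$$
C\big(J*|w^p(t_{j-1})|\big)(y)\le Ce^{2|x-y|}\big(J*|w^p(t_{j-1})|\big)(x).
$$
Insert this in Duhamel's formula for $K_{j+1}-K_j$. The Gaussian factors absorb the exponential, and \eqref{nonaut} follows.
\end{proof}

In particular, if $|w^p|\le W$ with $W$ small, then $\pm w^p(t_j)/W$ satisfies \eqref{A2}.

\begin{proposition}\label{frequency}
Let $u$ have initial data as in Theorem \ref{main}, with $E_0\le m^2$. If $\rho\le m$ on $[1,T+3]$ for an integer $T\ge1$, then
$$
\|u(t+1)-u(t)\|_{L^\infty}+\|\psi(t+1)-\psi(t)\|_{L^\infty}\lesssim E_0\qquad(0\le t\le T+1).
$$
\end{proposition}

\begin{proof}
On any fixed time interval this follows from Lemma \ref{short}(i), since $\bar u(t+\Psi_0)$ has period one. Let $p_+(t)$ and $p_-(t)$ be the supremum and infimum of $P$ over $\R^d\times[1,t]$, and let
$$
H(t)=\max|p_\pm(t)-1|\lesssim m .
$$
On $[1,t]$ we have $|\alpha^1|\le2H(t)$. Taking $\eps\int\tilde J\le\frac12$, we also have $\|\zeta^1(s+\tau)\|_{L^\infty}\le\frac12\|w^1(s)\|_{L^\infty}$ by \eqref{A1}. Hence
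\begin{equation}\label{WH}
\sup_{1\le s\le t}\|w^1(s)\|_{L^\infty}\lesssim E_0+H(t).
\end{equation}

Fix an integer $t\le T$ and let $p=p_+(t)$. Then $\alpha^p\ge0$ on $[1,t]$. By \eqref{WH} and \eqref{gauss}, $|w^p|\le W:=C(E_0+H(t))$ on $[1,t+1]$.

Let $t_0\in[t,t+1]$ and $\ell=\lfloor(t_0-1)/\tau p\rfloor$. The times $t_j$ with $-\ell\le j\le-1$ lie in $[1,t]$. By Lemma \ref{reduction} and Proposition \ref{positivity}, at each $x_0$ either $\alpha^p(x_0,t_0)>0$ or $|w^p(x_0,t_0)|\lesssim We^{-ct}$. In both cases $P(x_0,t_0)\le p+CWe^{-ct}$.

The same argument applies to $-w^p$ with $p=p_-(t)$. Thus
$$
H(t+1)\le H(t)+Ce^{-ct}\big(E_0+H(t)\big).
$$
Since $H(1)\lesssim E_0$ and $\sum e^{-ct}<\infty$, we get $H(T+1)\lesssim E_0$. Now \eqref{WH} gives the bound on $u$. The bound on $\psi$ follows, because \eqref{crude} excludes an integer jump of $\psi$ over one unit of time.
\end{proof}

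\subsection{Refined estimate of the residual}

Put $t_*=1+m^{-1/2}$.

\begin{proposition}\label{residual}
Suppose that $\rho\le m$ on $[1,t_0]$. Then
\begin{align}
\rho_0(t_0)&\lesssim\rho(1)+m^{5/4}&&\text{if }t_0\le t_*,\label{early}\\
\|z(t_0)\|_{C^2}+\|\nabla^2\psi(t_0)\|_{L^\infty}&\lesssim m^{5/4}&&\text{if }t_0\ge t_*.\label{late}
\end{align}
\end{proposition}

\begin{proof}
Fix $x_0$. Let $\sigma=\min(t_0-1,m^{-1/2})$ and $\theta=\psi(x_0,t_0-\sigma)$. On $[t_0-\sigma,t_0]$, the function $\tilde Y=Y-(\theta,0)$ solves \eqref{frozen} with the source
$$
F=\big(\cB(\Psi)-\cB(\theta+t)\big)\Delta Y+\big(\cA(\Psi)-\cA(\theta+t)\big)Y+\cN .
$$
Only $z$ enters the middle term, as $\cA\Pi=0$. By \eqref{crude},
$$
|F|+|\nabla F|\lesssim m^2(1+\sigma+|x-x_0|),\qquad
|\tilde Y(x,t_0-\sigma)|\le\rho(t_0-\sigma)(1+|x-x_0|).
$$
We evaluate Duhamel's formula at $(x_0,t_0)$ and use \eqref{G1}. If $t_0\le t_*$, we get
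$$
|z|+|\nabla Y|\lesssim\rho(1)+m^2(1+\sigma)^{3/2},
$$
which gives \eqref{early}. If $t_0\ge t_*$, then $\sigma=m^{-1/2}$. Placing one derivative on $F$ during the last unit of time, we get
$$
|z|+|\nabla^2Y|\lesssim m\sigma^{-1/2}+m^2\sigma\log\sigma\lesssim m^{5/4}.
$$
Interpolation bounds $\nabla z$ and gives \eqref{late}.
\end{proof}

\section{The Whitham equation}

We now average the phase over one period, setting $\bar\psi(t)=\int_t^{t+1}\psi(s)\,ds$.

\begin{lemma}\label{averaged}
Let $m$ be small and $\|g\|\le m^2$. If $t\ge t_*$ and $\rho\le m$ on $[1,t+1]$, then at time $t$
\begin{equation}\label{whitham}
\bar\psi_t=a\Delta\bar\psi+b|\nabla\bar\psi|^2+V+\nabla\cdot R_1+R_0,
\end{equation}
where $|R_1|\lesssim m^{5/4}$, $|\nabla R_1|\lesssim m$ and $|R_0|\lesssim m^{9/4}$. Moreover, $|\bar\psi-\psi|+|\nabla\bar\psi-\nabla\psi|\lesssim m^{5/4}$.
\end{lemma}

\begin{proof}
Let $(\cB_{11},\cB_{12})$ be the first row of $\cB$, so that $\cB_{11}=\bar u^{ad}\cdot D\bar u'$. By \eqref{N} and \eqref{late}, the first component of \eqref{Yeq} reads
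$$
\psi_t=\nabla\cdot\big(\cB_{11}\nabla\psi+\cB_{12}\nabla z\big)
+\big(\bar u^{ad}\cdot D\bar u''-\cB_{11}'\big)|\nabla\psi|^2+\bar u^{ad}\cdot g(x,\bar u)+O(m^{9/4}),
$$
with all periodic coefficients evaluated at $\Psi$.

By \eqref{late}, $|\psi_t|+|\nabla^2\psi|\lesssim m^{5/4}$. By interpolation, both $\psi$ and $\nabla\psi$ vary by $O(m^{5/4})$ over $[t,t+1]$. In particular, the average of each periodic coefficient over this interval equals its mean up to a relative error $O(m^{5/4})$.

The means of $\cB_{11}$, $\bar u^{ad}\cdot D\bar u''-\cB_{11}'$ and $\bar u^{ad}\cdot g$ are $a$, $b$ and $V$. Integrating over $[t,t+1]$ gives \eqref{whitham} with
$$
R_1=\int_t^{t+1}\big(\cB_{11}\nabla\psi+\cB_{12}\nabla z\big)ds-a\nabla\bar\psi .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $E_0>0$. Let $m=C_*E_0^{1/2}$, where $C_*\ge1$ is to be chosen. As long as $m$ is small, none of the preceding constants depends on $C_*$.

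\medskip
{\it (i) (Proof of \eqref{est1} and \eqref{est2}).}
Suppose that $\rho\le m$ on $[1,T+3]$ for some integer $T\ge1$. For $T=1$ and $C_*$ large, this holds by Lemma \ref{short}(i). We claim that
\begin{equation}\label{close}
\rho_0(T)\lesssim E_0^{1/2}+m^{11/10}.
\end{equation}
If $T\le t_*$, this follows from \eqref{early}. Otherwise we work at the fixed time $T$ and define
$$
\psi_2=(m^2-a\Delta)^{-1}\nabla\cdot R_1=\int_0^\infty e^{s(a\Delta-m^2)}\nabla\cdot R_1\,ds .
$$
Heat kernel bounds give
\begin{equation}\label{psi2}
|\psi_2|\lesssim m^{1/4},\qquad
|\nabla\psi_2|\lesssim\int_0^\infty e^{-m^2s}\min\big(s^{-1}m^{5/4},\,s^{-1/2}m\big)ds\lesssim m^{6/5}.
\end{equation}
By Proposition \ref{frequency}, $|\bar\psi_t|=|\psi(T+1)-\psi(T)|\lesssim E_0$. Hence \eqref{whitham} shows that $\psi_1=\bar\psi-\psi_2$ satisfies
$$
\big|a\Delta\psi_1+b|\nabla\psi_1|^2\big|\lesssim E_0+m^{11/5}=:r^{-2}.
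$$
So the positive function $Z=e^{b\psi_1/a}$ satisfies $|\Delta Z|\lesssim r^{-2}Z$. Harnack's inequality and the interior gradient estimate on balls of radius $r$ \cite[Theorems 8.20 and 3.9]{GT} give $|\nabla Z|\lesssim Z/r$.

Since $b\ne0$, this means that $|\nabla\psi_1|\lesssim E_0^{1/2}+m^{11/10}$. Together with \eqref{psi2}, \eqref{late} and Lemma \ref{averaged}, this proves \eqref{close}.

By Lemma \ref{short}(ii), $\rho\le C(E_0^{1/2}+m^{11/10})$ on $[T+3,T+4]$. Taking $C_*\ge2C$ and then $E_0$ small makes the right side at most $m$. By induction, $\rho\le m$ for all $t\ge1$. This is \eqref{est1}, and Proposition \ref{frequency} gives \eqref{est2}.

\medskip
{\it (ii) (Proof of \eqref{est3} and \eqref{freq}).}
For $t\ge t_*$, now define
$$
\psi_2(t)=\int_0^{t-t_*}e^{s(a\Delta-m^2)}\nabla\cdot R_1(t-s)\,ds .
$$
This function also satisfies \eqref{psi2}. By \eqref{whitham}, $\psi_1=\bar\psi-\psi_2$ solves \eqref{hj} with $V$ replaced by $V+O(m^{11/5})$.

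After the Cole--Hopf transformation, both equations are linear with bounded potentials, and both solutions grow at most exponentially in $x$. The maximum principle gives
$$
\|\psi_1(t)-h(t)\|_{L^\infty}\le\|\bar\psi(t_*)-h(t_*)\|_{L^\infty}+Cm^{11/5}(t-t_*).
$$
For $t\le t_*+1$, both $\psi$ and $h$ are within $CE_0t_*\lesssim E_0^{3/4}$ of $\Psi_0$. For $\psi$ this follows from Proposition \ref{frequency} and Lemma \ref{short}(i). For $h$ it follows by comparison with $\Psi_0\pm CE_0t$.

Altogether, $\|\psi(t)-h(t)\|_{L^\infty}\lesssim E_0^{1/8}+E_0^{11/10}t$, which implies \eqref{est3}. Lemma \ref{scalar} then gives \eqref{freq}.
\end{proof}

\begin{remark}\label{sharp}
Let $g=\eps v(x)f(u)$, where $\|v\|_{C^3}\le2$ and $v=\pm1$ on two balls of radius $1/\eps$. Suppose that $\rho\le m=C_*\eps^{1/2}$ for all $t\ge1$, with $C_*$ fixed and large. Test \eqref{whitham} against smooth probability densities $\varphi_\pm$ adapted to the two balls. As $\eps\to0$,
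$$
\frac d{dt}\int\varphi_\pm\bar\psi=b\int\varphi_\pm|\nabla\bar\psi|^2\pm\eps+o(\eps).
$$
Since $\int(\varphi_+-\varphi_-)\bar\psi$ is bounded in time, $|b|\sup|\nabla\bar\psi|^2\ge2\eps-o(\eps)$. This shows that \eqref{est1} is sharp when $b\ne0$, and impossible when $b=0$. The latter is the obstruction found in \cite{SM}.
\end{remark}

\section{Time-periodic states}

\begin{proof}[Proof of Theorem \ref{periodic}]
In steps (i)--(iii) we work on the torus $\mathbb T$ defined by the lattice.

\medskip
{\it (i) (Existence).}
Let $u$ be a solution as in the statement, and let $p=\limsup_{t\to\infty}\max_xP(x,t)$. Then $|p-1|\lesssim E_0$. Translate $u$ in time along a sequence that realizes the upper limit. By parabolic compactness, a subsequence converges to an entire solution $u_*$ with $\rho\le m$.

For $u_*$ we have $\alpha^p\ge0$ everywhere, and $\alpha^p(x_0,0)=0$ at some $x_0$. Lemma \ref{reduction} and Proposition \ref{positivity}, with $\ell\to\infty$, give $w^p(-\tau p)\equiv0$. Thus $u_*$ is $p$-periodic for $t\ge-\tau p$, and its orbit lies in the $\omega$-limit set of $u$.

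\medskip
{\it (ii) (Stability).}
For $u_*$, equation \eqref{vp} is the linearized equation, and the operators $K_j$ all equal one compact operator $K$ on $C(\mathbb T)$. It is conjugate to the $\tau$th power of the monodromy operator. Condition \eqref{A2} holds trivially for every sequence. The time derivative gives a fixed vector
$$
q=(q_1,q_2)=Q(\Psi)^{-1}\partial_tu_*,\qquad q_1\ge\tfrac12 .
$$

Suppose that $Kw=\lambda w$, with $|\lambda|\ge1$ and $w=(\alpha,\zeta)\ne0$. Take $w$ real if $\lambda$ is real. By \eqref{A1}, $\alpha\not\equiv0$, so we may assume that $\Re\alpha>0$ somewhere.

Let $S$ be the closure of $\{\lambda^j:j\le0\}$. Let $M>0$ be the maximum of $\Re(s\alpha(x))/q_1(x)$ over $S\times\mathbb T$, attained at $(s_0,x_0)$. The bounded sequence
$$
w_j=Mq-\Re(s_0\lambda^jw),\qquad j\le0,
$$
has nonnegative first components, and that of $w_0$ vanishes at $x_0$. Proposition \ref{positivity} gives $w_{-1}=0$. So $q$ lies in the span of $w$ and $\bar w$. Hence $\lambda=1$ and $w$ is a multiple of $q$.

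Next suppose that $Kw=w+q$ with $w$ real. Let $M=\max\alpha/q_1$, attained at $x_0$, and put $w_j=(M-1-j)q-w$. Then $w_{j+1}=Kw_j$. The first component of $w_j$ is nonnegative for $j\le-1$, while that of $w_0$ is at most $-\frac12$ at $x_0$. Since $|w_j|\le C\ell$ for $-\ell\le j\le0$, Proposition \ref{positivity} gives $\frac12\le C\ell e^{-c\ell}$ for all $\ell$, which is absurd.

Thus $1$ is an algebraically simple Floquet multiplier of $u_*$, and all others lie in the open unit disk. By \cite[Theorem 8.2.3]{He}, such a periodic orbit of an autonomous semilinear parabolic equation attracts a neighborhood of itself exponentially, with asymptotic phase. By (i), $u$ enters this neighborhood.

\medskip
{\it (iii) (Uniqueness).}
The periodic pairs $(\Psi_0,v_0)$ with $E_0\le\eps_0$ form a convex set. By (i) and (ii), this set is covered by the basins of attracting periodic orbits. These basins are open and disjoint, so only one of them meets the set. Applying Theorem \ref{main} with $\Psi_0=0$ and $v_0=0$ gives the stated bounds on $u_*$ and $p_*$.

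\medskip
{\it (iv) (Arbitrary $g$).}
Multiply $g$ by a smooth cutoff at scale $R\ge1$, equal to one on the ball of radius $R$, and extend periodically. The resulting $g_R$ satisfies $\|g_R\|\lesssim\|g\|$. The corresponding time-periodic solutions satisfy \eqref{est1} uniformly in $R$, have periods $1+O(\|g\|)$, and have uniformly bounded derivatives. A subsequence converges locally uniformly, as $R\to\infty$, to the required solution.
\end{proof}

\appendix
\section{Two scalar lemmas}\label{app}

\begin{lemma}\label{coeff}
Let $\chi$ be given by \eqref{phi} with $\kappa$ small, and write $\chi^{-N}=\sum_sc_{N,s}\lambda^s$. There are an interval $I\subset(0,\frac12)$ and $c_0,\eps_1\in(0,1)$ such that, for large $N$,
$$
c_{N,s}>0\ \text{ if }s/N\in I,\qquad \sum_{s/N\notin I}|c_{N,s}|(1+\eps_1)^s\le e^{-c_0N}.
$$
\end{lemma}

\begin{proof}
The function $\mathcal L=-\log\chi$ is analytic and equals $\kappa(\lambda-1)+O(\kappa^{5/4})$ on $|\lambda|\le\frac74$. On $[\frac34,\frac54]$, the function $\mathfrak m(r)=r\mathcal L'(r)$ is therefore positive and small, with $\mathfrak m'>0$. Let $I=[\mathfrak m(\frac34),\mathfrak m(\frac54)]$.

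For $r\in[\frac34,\frac54]$ and $|\vartheta|\le\pi$, the left side below is even in $\vartheta$, so
$$
\Re\mathcal L(re^{i\vartheta})-\mathcal L(r)=-\kappa r(1-\cos\vartheta)+O(\kappa^{5/4}\vartheta^2)\le-c\vartheta^2 .
$$
If $s/N=\mathfrak m(r)$, Cauchy's formula on $|\lambda|=r$ and Laplace's method give, uniformly in $r$,
$$
c_{N,s}=e^{N\mathcal L(r)}r^{-s}\big(2\pi Nr\,\mathfrak m'(r)\big)^{-1/2}\big(1+o(1)\big)>0 .
$$

For all $s$, Cauchy's formula gives $|c_{N,s}|\le e^{N\mathcal L(r)}r^{-s}$. We use $r=\frac34$ to the left of $NI$ and $r=\frac54$ to the right. The two resulting geometric sums are controlled by their terms adjacent to $NI$. Those terms are exponentially small: since $y\mapsto\mathcal L(e^y)$ is strictly convex and vanishes at $0$, we have $\mathcal L(r)-\mathfrak m(r)\log r<0$ for $r\ne1$. The factor $(1+\eps_1)^s$ is harmless for small $\eps_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{scalar}]
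Let $\mathcal H=a\Delta+\frac baV$ and $\sigma=\sup\operatorname{spec}\mathcal H$. Then $Z=e^{bh/a}$ solves $Z_t=\mathcal HZ$, with data bounded above and away from zero.

The principal Dirichlet eigenvalues of $\mathcal H$ on balls about $x$ increase to $\sigma$, and the eigenfunctions provide subsolutions. Hence $\liminf t^{-1}\log Z(x,t)\ge\sigma$.

For the upper bound, split the datum into its parts inside and outside the ball of radius $Rt$ about $x$. The spectral theorem and $L^2$--$L^\infty$ smoothing bound the first contribution by $C(Rt)^{d/2}e^{\sigma t}$. Gaussian bounds control the second by $Ce^{(C-cR^2)t}$. Taking $R$ large completes the proof.
\end{proof}

\end{document}
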